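\documentclass[11pt, a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{thm-restate}
\usepackage{booktabs}
\usepackage{hyperref}
\usepackage[linesnumbered,noend,ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\SetKwInput{KwInput}{Input}
\SetKwInput{KwOutput}{Output}

\newcommand{\M}{\mathbf M}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\OPT}{\mathsf{OPT}}

\title{Auction Prices for Submodular Matroid Intersection:\\ Beating the Ratio $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the maximization of a monotone submodular function over the common independent sets of two matroids. The best known approximation ratio has been $1/2-\varepsilon$ since the work of Lee, Sviridenko, and Vondr\'ak, even for bipartite matchings. We show that $1/2$ is not the limit, by giving a deterministic polynomial-time algorithm with ratio $1/2+10^{-8}$.

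The algorithm is a local search in which elements enter the solution at a low level and may later be promoted. One step of the analysis is phrased with ascending and implicit prices, like those that Huang and Kobayashi used for matroid intersection. The prices show that, on a poor local optimum, the objective is dominated by the coverage function of a graph of maximum degree two. Our potential function is designed to contradict this structure.

The same algorithm achieves the same ratio for all $2$-exchange systems, which include matchings and $b$-matchings in general graphs.
\end{abstract}

\section{Introduction}

An instance of \emph{submodular matroid intersection} consists of two matroids $\M_1=(E,\I_1)$ and $\M_2=(E,\I_2)$ and a monotone submodular function $f\colon 2^E\to\mathbb R_+$. The task is to maximize $f(S)$ over $S\in\I_1\cap\I_2$. For linear $f$, this is weighted matroid intersection, which can be solved exactly~\cite{Edmonds70,Frank81}. For general $f$, it contains maximum coverage, submodular welfare maximization, and submodular bipartite matching.

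We work in the usual oracle model. A \emph{value query} returns $f(S)$ for a given set $S$, and an \emph{independence query} decides whether $S\in\I_i$. An algorithm runs in polynomial time if it uses polynomially many queries and arithmetic operations.

\subsection{Previous Work}

\paragraph{One Matroid.}
Under a single matroid constraint, the best possible ratio is $1-1/e$. Calinescu, Chekuri, P\'al, and Vondr\'ak~\cite{CCPV11} attained it with the continuous greedy algorithm. A better constant would require superpolynomially many value queries~\cite{NW78}, and is NP-hard to achieve for coverage functions~\cite{Feige98}. Ordinary local search gives only $1/2$. Filmus and Ward~\cite{FW14} reached $1-1/e$ by \emph{non-oblivious} local search, which is guided by an auxiliary potential instead of $f$. Buchbinder and Feldman~\cite{BF24} obtained a deterministic version, with ratio $1-1/e-\varepsilon$, by dividing the solution into color classes.

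\paragraph{Two Matroids.}
Fisher, Nemhauser, and Wolsey~\cite{FNW78} showed that the greedy algorithm has ratio $1/3$. Lee, Sviridenko, and Vondr\'ak~\cite{LSV10} improved this to $1/2-\varepsilon$, for every fixed $\varepsilon>0$, by local search with exchanges of size $O(1/\varepsilon)$. Feldman, Naor, Schwartz, and Ward~\cite{FNSW11} proved the same ratio for $2$-exchange systems. To our knowledge, it has remained open whether any constant larger than $1/2$ is achievable, even for bipartite matchings. Table~\ref{tab:summary} lists these results.

Later work has advanced in other directions. Huang and Sellier~\cite{HS23} went beyond $1/2$ in the special case of vertex cover objectives. Chekuri, Rohwedder, Singer, Vondr\'ak, and Zenklusen~\cite{CRSVZ26} recently obtained the ratio $1/2-\varepsilon$ while nearly meeting a lower bound on the size of the solution. For $k$ matroids, Feldman and Ward~\cite{FW26} obtained the ratio $1/(0.819k+O(\sqrt k))$, and Singer and Thiery~\cite{ST26} obtained $1/(k/2+o(k))$. These two bounds improve on the ratio $1/(k+\varepsilon)$ of~\cite{LSV10} when $k$ is large.

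\begin{table}[tb]
\centering
\caption{Polynomial-time algorithms for general monotone submodular objectives.}
\label{tab:summary}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lccc}
\toprule
Algorithm & Constraint & Ratio & Det./Rand.\\
\midrule
Fisher--Nemhauser--Wolsey~\cite{FNW78} & two matroids & $1/3$ & Det.\\
Lee--Sviridenko--Vondr\'ak~\cite{LSV10} & two matroids & $1/2-\varepsilon$ & Det.\\
Feldman--Naor--Schwartz--Ward~\cite{FNSW11} & $2$-exchange & $1/2-\varepsilon$ & Det.\\
\textbf{Theorem~\ref{thm:main}} & two matroids & $1/2+10^{-8}$ & Det.\\
\textbf{Theorem~\ref{thm:exchange}} & $2$-exchange & $1/2+10^{-8}$ & Det.\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Our Contributions}

Our main result answers the above question for arbitrary matroids and arbitrary monotone submodular functions.

\begin{restatable}{theorem}{mainthm}
\label{thm:main}
Submodular matroid intersection admits a deterministic polynomial-time $(1/2+10^{-8})$-approximation algorithm.
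\end{restatable}

The theorem is qualitative. The gain over $1/2$ is an absolute constant, but it is very small and we have not optimized it. The degree of the polynomial is a very large constant.

\paragraph{Matchings in General Graphs.}
The algorithm only needs to test whether a set is feasible, so it can also be run under other constraints. Our second result covers the $2$-exchange systems of~\cite{FNSW11}, whose definition is recalled in Section~\ref{sec:exchange}.

\begin{restatable}{theorem}{exchangethm}
\label{thm:exchange}
Maximizing a monotone submodular function over a $2$-exchange system admits a deterministic polynomial-time $(1/2+10^{-8})$-approximation algorithm.
\end{restatable}

As shown in~\cite{FNSW11}, these systems include $b$-matchings in general graphs, stable sets in claw-free graphs, and matroid parity in strongly base orderable matroids.

\subsection{Our Technique}

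One step of our analysis resembles the auction framework of Huang and Kobayashi~\cite{HK26} for linear objectives. In that framework, prices only ascend, and at the end they split the weights between the two matroids up to a factor $1-\varepsilon$. Only the elements of the current solution need explicit prices. Any other element is priced implicitly, through the cheapest element of its fundamental circuit.

We run an auction of this kind in the analysis, between a local optimum $S$ and an optimal solution. The weights on $S$ are marginal values along an ordering, a familiar device in submodular maximization~\cite{CK15,Ward12}. One ordering gives the known ratio $1/2-\varepsilon$. We use \emph{all} orderings, and obtain an upper bound on $f(C)$ for every $C\subseteq S$.

Here is an informal account of how this helps. Suppose that the optimal value is $1$ and that $f(S)\approx 1/2$. The prices give an edge-weighted graph on $S$, of maximum degree two and total weight about $1/2$, such that $f(C)$ is essentially at most the weight of the edges meeting $C$. The individual values of the elements of $S$ therefore add up to at most about $1$. A suitable term in the potential pushes this sum up to $1$. Then each element is worth the full weight of its edges, and it must share the weight of each edge with the neighbor at the other end.

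This forces every part of $S$ to be redundant. Let $R$ be a random sample of density $0.4$. Given the sampled elements of the rest of $S$, a part retains at most a $0.68$ fraction of the sum of its individual values. If we keep replacing old elements with new ones, the value of the sample therefore drifts down to at most $0.4\cdot 0.68=0.272$. But then the optimal solution retains a fraction $1-0.272>0.68$ of its value given the sample, so it offers new elements that are not redundant enough. The gain over $1/2$ comes from this mismatch.

To turn this into a proof, we keep the elements of $S$ at two levels, \emph{new} and \emph{old}. As with the price levels in~\cite{HK26}, an element starts at the bottom, and its level can only rise while it stays in $S$. The potential is non-oblivious in the sense of~\cite{FW14} and uses color classes as in~\cite{BF24}. Its new feature is that it rewards value \emph{conditional on a sample of the old elements}.

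\subsection{Paper Organization}

Section~\ref{sec:prelim} collects notation and standard facts. Section~\ref{sec:auction} describes the auction and the graph obtained from it. Section~\ref{sec:algorithm} presents the algorithm and proves Theorem~\ref{thm:main}, and Section~\ref{sec:exchange} proves Theorem~\ref{thm:exchange}. Section~\ref{sec:conclusion} lists open questions.

\section{Preliminary}
\label{sec:prelim}

\subsection{Notation}
\label{sec:notation}

We abbreviate $S\cup\{e\}$ and $S\setminus\{e\}$ to $S+e$ and $S-e$, and write $\chi_S$ for the characteristic vector of $S$. A vector $w$ is taken to be zero outside its index set, and $w(S)=\sum_{e\in S}w(e)$. A set is \emph{feasible} if it lies in $\I_1\cap\I_2$, and $\OPT$ denotes the largest value of a feasible set. If $S\in\I_i$ and $S+e\notin\I_i$, then $C_i(S\mid e)$ denotes the unique circuit of $\M_i$ in $S+e$. Deleting any element of this circuit from $S+e$ leaves a set in $\I_i$.

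For $A,T\subseteq E$, let $f(A\mid T)=f(A\cup T)-f(T)$. Since $f$ is monotone and submodular, $f(A\mid T)\le f(A\mid T')$ whenever $T'\subseteq T$. Moreover, $f(\cdot\mid T)$ is monotone, submodular, and subadditive.

We make the following assumptions without loss of generality.
\begin{itemize}
\item $f(\emptyset)=0$, because we can subtract $f(\emptyset)$ from $f$.
\item Every singleton is feasible, because the other elements can be deleted. Also $\OPT>0$, since otherwise the problem is trivial.
\item For every feasible set $S$, some optimal solution is disjoint from $S$. To ensure this, replace each element with two copies. A set of copies is independent in $\M_i$ if it contains at most one copy of each element and its underlying set is independent. Its value is the value of its underlying set.
\end{itemize}
Let $n=|E|$ after these changes, and let $f_{\max}=\max_{e\in E}f(\{e\})$. Then $f_{\max}\le\OPT\le nf_{\max}$.

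From now on, $\varepsilon=10^{-9}$. A \emph{short exchange} for a feasible set $S$ is a pair $(X,Y)$ such that $X\subseteq S$, $Y\subseteq E\setminus S$, $|X|,|Y|\le 1/\varepsilon$, and $(S\setminus X)\cup Y$ is feasible.

\subsection{Basic Properties}

The facts in this subsection are standard. The first is the description of the matroid intersection polytope.

\begin{theorem}[Edmonds~\cite{Edmonds70}]
\label{thm:edmonds}
If a vector lies in the convex hull of $\{\chi_T\mid T\in\I_i\}$ for both $i=1$ and $i=2$, then it lies in the convex hull of $\{\chi_T\mid T\in\I_1\cap\I_2\}$.
\end{theorem}

\begin{lemma}
\label{lem:hall}
Let $S,B\in\I_i$ be disjoint, and let $B'=\{b\in B\mid S+b\notin\I_i\}$. There is an injection $\varphi\colon B'\to S$ with $\varphi(b)\in C_i(S\mid b)$ for all $b\in B'$.
\end{lemma}

\begin{proof}
Every $Y\subseteq B'$ is independent and is spanned by $\bigcup_{b\in Y}(C_i(S\mid b)-b)$. Hence this union has at least $|Y|$ elements, and Hall's theorem applies.
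\end{proof}

The next lemma bounds the effect of an exchange by a linear function.

\begin{lemma}
\label{lem:prefix}
Let $A,B,T\subseteq E$ with $A\cap B=\emptyset$. There is a vector $w\in\mathbb R_+^B$ with $w(B)=f(B\mid A\cup T)$ and the following property. For every $C\subseteq A$, there is a vector $y\in\mathbb R_+^A$ such that $y(A)=f(A\mid T)$, $y(C)=f(C\mid T)$, and
\[
f((A\setminus X)\cup Y\mid T')\ \ge\ f(A\mid T)+w(Y)-y(X)
\]
for all $X\subseteq A$, $Y\subseteq B$, and $T'\subseteq T$.
\end{lemma}

\begin{proof}
List the elements of $C$, then those of $A\setminus C$, and then those of $B$ in a fixed order. Give each element its marginal value with respect to $T$ together with all its predecessors. This defines $y$ on $A$ and $w$ on $B$, and $w$ does not depend on $C$. The three sums telescope to the stated values. By submodularity, $f(U\mid T)\ge y(U)+w(U)$ for all $U\subseteq A\cup B$. Take $U=(A\setminus X)\cup Y$ and use $f(U\mid T')\ge f(U\mid T)$.
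\end{proof}

Finally, we fix a random subset of $E$ with a small sample space. Let $\rho=2/5$.

\begin{lemma}[see~\cite{Joffe74}]
\label{lem:sample}
There is a random set $R\subseteq E$, on an explicit sample space of size $O(n^3)$, such that the events $e\in R$ have probability $\rho$ and are $3$-wise independent. It satisfies $\Ex f(B\cap R)\ge\rho f(B)$ for all $B\subseteq E$.
\end{lemma}

\begin{proof}
Identify $E$ with a subset of a field of order $5^k$, where $k\ge 1$ and $n\le 5^k\le 5n$. Fix a set $J$ of $2\cdot 5^{k-1}$ field elements. Let $R=\{e\in E\mid g(e)\in J\}$, where $g$ is a uniformly random polynomial of degree at most two. The values of $g$ at three distinct points are independent and uniform, which gives the first assertion. For the second, Lemma~\ref{lem:prefix} with $A=T=\emptyset$ gives $\Ex f(B\cap R)\ge\Ex\, w(B\cap R)=\rho f(B)$.
\end{proof}

\section{Implicit Prices from an Ascending Auction}
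\label{sec:auction}

In this section, $S$ and $B$ are disjoint feasible sets. We call a pair of vectors $y\in\mathbb R_+^S$ and $w\in\mathbb R_+^B$ \emph{stable} if $w(Y)\le y(X)$ for every short exchange $(X,Y)$ for $S$ with $Y\subseteq B$. We show that a stable pair is supported by prices. These prices form an approximate weight splitting in the sense of Frank~\cite{Frank81}, and their existence is closely related to the exchange properties in~\cite{LSV10}. We construct them directly, using the implicit prices of~\cite{HK26}.

\subsection{Auction Description}

Introduce a dummy element $\bot$ with $y(\bot)=0$. For $b\in B$ and $i\in\{1,2\}$, let
\[
D_i(b)=
\begin{cases}
\{\bot\} & \text{if } S+b\in\I_i,\\
C_i(S\mid b)-b & \text{otherwise.}
\end{cases}
\]
This set is nonempty because there are no loops, and $S+b-a\in\I_i$ for every $a\in D_i(b)$.

Each $a\in S+\bot$ has two explicit prices, $\pi_1(a)$ and $\pi_2(a)=y(a)-\pi_1(a)$. Each $b\in B$ has two implicit prices
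\[
p_i(b)=\min\{\pi_i(a)\mid a\in D_i(b)\}\qquad(i=1,2).
\]
Thus $p_i(b)$ is what it costs $b$ to make room for itself in $\M_i$.

Initially, $\pi_1=0$. In each round, every $b\in B$ has the budget $(1-\varepsilon)w(b)$. It reserves $p_2(b)$ for the second matroid and offers the remainder $(1-\varepsilon)w(b)-p_2(b)$ to every $a\in D_1(b)$. At the end of the round, each $\pi_1(a)$ is replaced by the maximum of its current value and the offers that $a$ received. The auction is used only in the analysis, so we let it run for infinitely many rounds.

\subsection{Key Invariant}

A \emph{chain} is a sequence $(a_0,b_1,a_1,\dots,b_k,a_k)$ with $k\ge 0$, $a_j\in S+\bot$, and $b_j\in B$, such that $a_{j-1}\in D_2(b_j)$ and $a_j\in D_1(b_j)$ for $j=1,\dots,k$. Elements may be repeated. The following lemma cuts long chains into short pieces, as is done for alternating paths in~\cite{LSV10}.

\begin{lemma}
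\label{lem:chain}
If $(y,w)$ is stable, then every chain satisfies $(1-\varepsilon)\sum_{j=1}^k w(b_j)\le\sum_{j=0}^k y(a_j)$.
\end{lemma}

\begin{proof}
We first show that, when $k<1/\varepsilon$, the inequality holds without the factor $1-\varepsilon$. With the convention $\chi_{\{\bot\}}=0$, let
\[
x=\chi_S+\frac1{k+1}\Bigl(\sum_{j=1}^k\chi_{\{b_j\}}-\sum_{j=0}^k\chi_{\{a_j\}}\Bigr).
\]
This is the average of the characteristic vectors of $S-a_0$ and $S+b_j-a_j$ for $j=1,\dots,k$, which all lie in $\I_1$. It is also the average for $S-a_k$ and $S+b_j-a_{j-1}$ for $j=1,\dots,k$, which all lie in $\I_2$. By Theorem~\ref{thm:edmonds}, $x$ is a convex combination of vectors $\chi_T$ with $T$ feasible.

Outside the chain, $x$ agrees with the $0/1$ vector $\chi_S$, and hence so does every $\chi_T$ with a positive coefficient. Thus $(S\setminus T,T\setminus S)$ is a short exchange with $T\setminus S\subseteq B$, and $w(T\setminus S)\le y(S\setminus T)$. Averaging over $T$ gives $\sum_j w(b_j)\le\sum_j y(a_j)$.

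For general $k$, choose the residue class of indices modulo $1/\varepsilon$ on which $\sum w(b_j)$ is smallest, and delete these $b_j$ from the sequence. This removes at most an $\varepsilon$ fraction of $\sum_j w(b_j)$. The sequence falls apart into chains with fewer than $1/\varepsilon$ terms from $B$, and each term $a_j$ lies in exactly one of them. We add their inequalities.
\end{proof}

\begin{lemma}
\label{lem:prices}
If $(y,w)$ is stable, then the prices converge. In the limit, $\pi_1,\pi_2\ge 0$ and
\[
(1-\varepsilon)w(b)\le p_1(b)+p_2(b)\qquad\text{for all } b\in B.
\]
\end{lemma}

\begin{proof}
We show the following invariant: for each $a\in S+\bot$, there is a chain with $a_k=a$ such that
\[
\pi_1(a)=(1-\varepsilon)\sum_{j=1}^k w(b_j)-\sum_{j=0}^{k-1}y(a_j).
\]
Initially, the chain with $k=0$ works. Suppose that $\pi_1(a)$ is raised to the offer of $b$, and let $a'\in D_2(b)$ attain $p_2(b)$ at the start of the round. The offer equals $(1-\varepsilon)w(b)-y(a')+\pi_1(a')$. Hence we can append $b$ and $a$ to the chain that $a'$ had at the start of the round.

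By the invariant and Lemma~\ref{lem:chain}, we always have $0\le\pi_1(a)\le y(a)$. Since $\pi_1$ never decreases, it converges. After each round, $\pi_1(a)$ is at least every offer made to $a$ in that round. In the limit, this gives $\pi_1(a)\ge(1-\varepsilon)w(b)-p_2(b)$ for all $a\in D_1(b)$.
\end{proof}

\subsection{The Conflict Graph}

A \emph{conflict graph} has vertex set $S$ and edge set $B$. Each edge $b$ has a set $\Gamma(b)\subseteq S$ of zero, one, or two \emph{ends}, and each vertex is an end of at most two edges. It is important below that one graph serves all stable pairs.

\begin{proposition}
\label{prop:graph}
There is a conflict graph such that every stable pair $(y,w)$ and every $C\subseteq S$ satisfy
\[
(1-\varepsilon)\,w(\{b\in B\mid\Gamma(b)\cap C=\emptyset\})\ \le\ y(S\setminus C).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:hall}, there are maps $\varphi_i\colon B\to S+\bot$ with $\varphi_i(b)\in D_i(b)$ that take each value in $S$ at most once. Let $\Gamma(b)=\{\varphi_1(b),\varphi_2(b)\}-\bot$. For a stable pair, Lemma~\ref{lem:prices} gives
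\[
(1-\varepsilon)w(b)\le\pi_1(\varphi_1(b))+\pi_2(\varphi_2(b)),
\]
where all prices are nonnegative and $\pi_1(\bot)=\pi_2(\bot)=0$. Summing over the edges with no end in $C$, the right-hand sides add up to at most $\pi_1(S\setminus C)+\pi_2(S\setminus C)=y(S\setminus C)$.
\end{proof}

\section{Local Search with Two Levels}
\label{sec:algorithm}

\subsection{Algorithm Description}

Recall that $\varepsilon=10^{-9}$ and $\rho=2/5$. We also set
\[
m=2900,\qquad \alpha=4\cdot 10^{-6},\qquad \gamma=\varepsilon f_{\max}/n.
\]
A \emph{state} consists of a feasible set $S$, a partition of $S$ into a set $N$ of \emph{new} elements and a set $O$ of \emph{old} elements, and a color in $\{1,\dots,m\}$ for each element of $S$. Let $S_j$ and $O_j$ be the sets of elements of color $j$ in $S$ and $O$, respectively. With $R$ as in Lemma~\ref{lem:sample}, define
\[
L_S=\frac1\rho\sum_{j=1}^m\Ex f(S_j\cap R),\qquad L_O=\frac1\rho\sum_{j=1}^m\Ex f(O_j\cap R).
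\]
These are bounded substitutes for the sums of the individual values in $S$ and in $O$. The \emph{potential} of the state is
\[
\Phi=f(S)+\alpha\Psi,\qquad\text{where}\quad
\Psi=\Ex f(S\mid O\cap R)+\Ex f(N\mid O\cap R)+0.967\,L_O+29\,L_S .
\]
There are two kinds of \emph{moves}.
\begin{itemize}
\item An \emph{exchange move} is given by a short exchange $(X,Y)$ and a color $j$. It deletes $X$ and inserts the elements of $Y$ as new elements of color $j$. All other elements keep their levels and colors.
\item The \emph{promotion move} makes all new elements old, and changes no color.
\end{itemize}
Algorithm~\ref{alg:main} applies moves as long as the potential grows by more than $\gamma$.

\begin{algorithm}
\caption{Local Search with Two Levels}\label{alg:main}
\KwInput{Oracles for $\M_1$, $\M_2$, and $f$}
\KwOutput{A feasible set $S$}
$S,N,O\gets\emptyset$\;
\While{some move increases $\Phi$ by more than $\gamma$}{
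Apply such a move\;
}
\Return $S$\;
\end{algorithm}

\subsection{Query Complexity}

\begin{lemma}
\label{lem:time}
Algorithm~\ref{alg:main} can be implemented deterministically in polynomial time.
\end{lemma}

\begin{proof}
Every subset of $S$ has value at most $\OPT$. Hence
\[
0\le\Phi\le\bigl(1+\alpha(2+30m/\rho)\bigr)\OPT\le 2nf_{\max},
\]
and at most $2n^2/\varepsilon$ moves are applied. A state has $n^{O(1/\varepsilon)}$ candidate moves. For each of them, we test feasibility with two independence queries. We compute the resulting potential exactly, with $O(mn^3)$ value queries, by running through the sample space of $R$.
\end{proof}

\subsection{Properties of the Final State}

For the rest of this section, we consider the state in which the algorithm stops. We scale $f$ so that $\OPT=1$; then $n\gamma\le\varepsilon$. Let $B$ be an optimal solution disjoint from $S$, and fix the conflict graph of Proposition~\ref{prop:graph}. Write
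\[
F=f(S),\qquad Q=\Ex f(O\cap R),\qquad H=\Ex f(N\mid O\cap R),\qquad G=\Ex f(N\cap R\mid O\cap R).
\]
In this notation,
\begin{equation}
\label{eq:potential}
\Phi=F+\alpha\bigl((F-Q)+H+0.967\,L_O+29\,L_S\bigr).
\end{equation}
We assume that $F\le 2/3$, since otherwise there is nothing to prove.

We begin with the consequence of the promotion move.

\begin{lemma}
\label{lem:promotion}
It holds that $0.967\,L_S\le 0.967\,L_O+H+G+\varepsilon/\alpha$.
\end{lemma}

\begin{proof}
Promotion changes neither $F$ nor $L_S$. It turns $Q$ into $\Ex f(S\cap R)=Q+G$, $H$ into $0$, and $L_O$ into $L_S$. By~\eqref{eq:potential}, it changes $\Phi$ by $\alpha(0.967(L_S-L_O)-H-G)$. This is at most $\gamma\le\varepsilon$.
\end{proof}

We next turn to exchange moves. The following quantity is a lower bound on the total value that $B$ offers to the potential:
\begin{equation}
\label{eq:V}
V=(1-F)+\alpha\bigl((1-F)+(1-Q-H)+29(1-L_S/m)\bigr).
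\end{equation}
Since $F\le 2/3$, $0\le Q+H\le 1$, and $0\le L_S/m\le 1/\rho$, we have
\begin{equation}
\label{eq:Vbound}
0<V\le 1-F+31\alpha\le 2 .
\end{equation}

\begin{lemma}
\label{lem:linear}
There is a vector $w\in\mathbb R_+^B$ with $w(B)=V$ and the following property. For every $C\subseteq S$, there is a vector $y\in\mathbb R_+^S$ such that $y(S\setminus C)\le\Phi-f(C)$ and
\[
w(Y)-y(X)\le\gamma\qquad\text{for every short exchange $(X,Y)$ with $Y\subseteq B$.}
\]
\end{lemma}

\begin{proof}
Choose a color $j^*$ with $\Ex f(S_{j^*}\cap R)/\rho\le L_S/m$. We consider exchange moves with $Y\subseteq B$ and color $j^*$. For each outcome of $R$, we apply Lemma~\ref{lem:prefix} to each term of $\Phi$, taking its three sets $(A,B,T)$ as in the following table.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
\toprule
Term & Three sets & Lower bound on the total of $w$\\
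\midrule
$f(S)$ & $(S,\ B,\ \emptyset)$ & $1-F$\\
$f(S\mid O\cap R)$ & $(S,\ B,\ O\cap R)$ & $1-F$\\
$f(N\mid O\cap R)$ & $(N,\ B,\ O\cap R)$ & $1-f(N\cup(O\cap R))$\\
$f(O_j\cap R)$ & $(O_j\cap R,\ \emptyset,\ \emptyset)$ & $0$\\
$f(S_j\cap R)$, $j\ne j^*$ & $(S_j\cap R,\ \emptyset,\ \emptyset)$ & $0$\\
$f(S_{j^*}\cap R)$ & $(S_{j^*}\cap R,\ B\cap R,\ \emptyset)$ & $f(B\cap R)-f(S_{j^*}\cap R)$\\
\bottomrule
\end{tabular}
\end{center}
The last column follows from monotonicity and $f(B)=1$. In the first row, the distinguished subset in Lemma~\ref{lem:prefix} is the given set $C$. In the other rows, it is empty.

An exchange move creates no old element, so it replaces the conditioning set $O\cap R$ with a subset. Hence, in every row, Lemma~\ref{lem:prefix} shows that the move changes the term by at least $w(Y)-y(X)$, where $w$ and $y$ are the vectors of that row. Moreover, $y(S)$ equals the current value of the term.

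Now add the vectors of all rows, with the nonnegative coefficients that the terms have in $\Phi$, and take expectations. For the resulting vectors $w$ and $y$, the move changes $\Phi$ by at least $w(Y)-y(X)$. Since the algorithm has stopped, $w(Y)-y(X)\le\gamma$. We also have $y(S)=\Phi$, and the first row gives $y(C)\ge f(C)$. The vector $w$ does not depend on $C$.

By Lemma~\ref{lem:sample} and the choice of $j^*$,
\[
\frac1\rho\,\Ex\bigl[f(B\cap R)-f(S_{j^*}\cap R)\bigr]\ge 1-L_S/m .
\]
Together with $\Ex f(N\cup(O\cap R))=Q+H$, this gives $w(B)\ge V$. Finally, scale $w$ down so that $w(B)=V$. This preserves the required inequality.
\end{proof}

With $w$ as in Lemma~\ref{lem:linear}, give each edge $b$ of the conflict graph the \emph{weight}
\[
u(b)=(1-\varepsilon)\max\{w(b)-\gamma,\,0\}.
\]
For $C\subseteq S$, let $h(C)$ be the total weight of the edges with an end in $C$. Define
\[
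W=u(B),\qquad \Delta=\Phi-W .
\]
Since $n\gamma\le\varepsilon$ and $V\le 2$, we have
\begin{equation}
\label{eq:W}
V-3\varepsilon\le W\le V.
\end{equation}
The auction now shows that $h$ dominates $f$ on $S$, up to the error $\Delta$.

\begin{lemma}
\label{lem:domination}
Every $C\subseteq S$ satisfies $f(C)\le h(C)+\Delta$. In particular, $\Delta\ge 0$.
\end{lemma}

\begin{proof}
Let $y$ be the vector that Lemma~\ref{lem:linear} provides for $C$, and let $\tilde w(b)=\max\{w(b)-\gamma,0\}$. We check that $(y,\tilde w)$ is stable. Let $(X,Y)$ be a short exchange with $Y\subseteq B$, and let $Y'=\{b\in Y\mid\tilde w(b)>0\}$. If $Y'=\emptyset$, then $\tilde w(Y)=0\le y(X)$. Otherwise, $\tilde w(Y)\le w(Y')-\gamma\le y(X)$, because $(X,Y')$ is also a short exchange.

Proposition~\ref{prop:graph} therefore gives $W-h(C)\le y(S\setminus C)\le\Phi-f(C)$. Taking $C=\emptyset$ shows that $\Delta\ge 0$.
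\end{proof}

\subsection{Redundancy of the New Elements}

The next lemma is the main step of the analysis. It uses Lemma~\ref{lem:domination} and the degree bound of the conflict graph to show that the new elements lose much of their value when we condition on $O\cap R$.

\begin{lemma}
\label{lem:redundancy}
It holds that $32H+30G+29.977\,L_O\le 29.977\cdot 2W+\Delta/\alpha$.
\end{lemma}

\begin{proof}
Let $W_N$ be the total weight of the edges that have an end in $N$ and no end in $O$. Let $W_\times$ be the total weight of the edges that have one end in $N$ and one in $O$. Define
\[
\sigma=\sum_{o\in O}h(\{o\})-L_O+\frac{m\Delta}{\rho}.
\]
Each edge contributes at most twice its weight to $2W_N+W_\times+\sum_{o\in O}h(\{o\})$. Hence
\begin{equation}
\label{eq:budget}
2W_N+W_\times+\sigma\le 2W-L_O+m\Delta/\rho .
\end{equation}
For an outcome of $R$, let $Z_j=O_j\cap R$ and
\[
\sigma_R=\sum_{j=1}^m\Bigl(\sum_{o\in Z_j}h(\{o\})+\Delta-f(Z_j)\Bigr).
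\]
Then $\Ex\,\sigma_R=\rho\sigma$. Lemma~\ref{lem:domination} and the subadditivity of $h$ give $\sigma_R\ge 0$, so $\sigma\ge 0$.

A \emph{run} is a connected component of the subgraph induced by $N$. A run with $k$ vertices has at most $2k$ incidences with edges, and a spanning tree uses $2(k-1)$ of them. Thus a run has at most two neighbors in $O$. Given $R$, each run that has a neighbor in $O\cap R$ chooses one such neighbor uniformly at random as its \emph{anchor}. For $U\subseteq N$, let $s(U)$ be the total weight of the edges that join a vertex of $U$ to the anchor of the run of that vertex.

\begin{claim}
\label{clm:pointwise}
For every outcome of $R$ and of the anchors, and every $U\subseteq N$,
\[
f(U\mid O\cap R)\le h(U)-s(U)+\sigma_R+\Delta .
\]
\end{claim}

\begin{proof}[Proof of the claim]
For $j=1,\dots,m$, let $U_j$ consist of the vertices of $U$ whose run has an anchor in $Z_j$. Let $U_0$ consist of the remaining vertices of $U$. By subadditivity and submodularity,
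\[
f(U\mid O\cap R)\le f(U_0)+\sum_{j=1}^m f(U_j\mid Z_j).
\]
Lemma~\ref{lem:domination} gives $f(U_0)\le h(U_0)+\Delta$. For $j\ge 1$, it gives
\begin{align*}
f(U_j\mid Z_j)&\le h(U_j\cup Z_j)+\Delta-f(Z_j)\\
&\le h(U_j)-s(U_j)+\sum_{o\in Z_j}h(\{o\})+\Delta-f(Z_j).
\end{align*}
The second inequality holds because each edge counted by $s(U_j)$ is counted both in $h(U_j)$ and in the sum over $Z_j$. No edge joins two different runs, so $\sum_{j=0}^m h(U_j)=h(U)$. Also $\sum_{j=1}^m s(U_j)=s(U)$. Adding the inequalities proves the claim.
\end{proof}

\begin{claim}
\label{clm:expectation}
We have
\begin{align*}
H&\le W_N+0.68\,W_\times+0.4\,\sigma+\Delta,\\
G&\le 0.64\,W_N+0.272\,W_\times+0.4\,\sigma+\Delta .
\end{align*}
\end{claim}

\begin{proof}[Proof of the claim]
Consider an edge with ends $a\in N$ and $o\in O$. If $o$ is the only neighbor in $O$ of the run of $a$, then it is the anchor of that run with probability $\rho=0.4$. If the run has a second neighbor in $O$, then this probability is $\rho(1-\rho)+\rho^2/2=0.32$. By $3$-wise independence, these probabilities do not change when we condition on $a\in R$. Therefore,
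\[
\Ex\, s(N)\ge 0.32\,W_\times,\qquad \Ex\, s(N\cap R)\ge 0.4\cdot 0.32\,W_\times=0.128\,W_\times .
\]
Furthermore, $h(N)=W_N+W_\times$, and pairwise independence gives
\[
\Ex\, h(N\cap R)\le(2\rho-\rho^2)W_N+\rho W_\times=0.64\,W_N+0.4\,W_\times .
\]
Now take expectations in Claim~\ref{clm:pointwise}, first with $U=N$ and then with $U=N\cap R$.
\end{proof}

By Claim~\ref{clm:expectation}, the nonnegativity of $W_N$, $W_\times$, and $\sigma$, and~\eqref{eq:budget},
\begin{align*}
32H+30G&\le 51.2\,W_N+29.92\,W_\times+24.8\,\sigma+62\Delta\\
&\le 29.977\,(2W_N+W_\times+\sigma)+62\Delta\\
&\le 29.977\,(2W-L_O)+(29.977\,m/\rho+62)\Delta .
\end{align*}
Since $m/\rho=7250$, the coefficient of $\Delta$ is less than $250000=1/\alpha$. As $\Delta\ge 0$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We can now combine the lemmas to prove the main theorem.

\mainthm*

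\begin{proof}
Algorithm~\ref{alg:main} returns a feasible set, and it runs in polynomial time by Lemma~\ref{lem:time}. It remains to show that $F\ge 1/2+10^{-8}$.

Subtract~\eqref{eq:V} from~\eqref{eq:potential}. The terms involving $Q$ cancel, and $29+29/m=29.01$, so
\[
\Phi-V=(1+\alpha)(2F-1)+\alpha\bigl(2H+0.967\,L_O+29.01\,L_S-30\bigr).
\]
Since $29.01=30\cdot 0.967$ and $29.977=31\cdot 0.967$, we obtain
\begin{align*}
\Delta&\le\Phi-V+3\varepsilon &&\text{(by~\eqref{eq:W})}\\
&\le(1+\alpha)(2F-1)+\alpha\bigl(32H+30G+29.977\,L_O-30\bigr)+33\varepsilon &&\text{(by Lemma~\ref{lem:promotion})}\\
&\le(1+\alpha)(2F-1)+\alpha\bigl(29.977\cdot 2W-30\bigr)+\Delta+33\varepsilon &&\text{(by Lemma~\ref{lem:redundancy}).}
\end{align*}
The term $\Delta$ cancels. By~\eqref{eq:Vbound} and~\eqref{eq:W}, we have $2W\le 1-(2F-1)+62\alpha$. Substituting this bound and rearranging gives
\[
(1-28.977\,\alpha)(2F-1)\ \ge\ \alpha\,(0.023-29.977\cdot 62\,\alpha)-33\varepsilon .
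\]
Here $29.977\cdot 62\,\alpha<0.008$, so the right-hand side is at least
\[
4\cdot 10^{-6}\cdot 0.015-3.3\cdot 10^{-8}=2.7\cdot 10^{-8}.
\]
Since $0<1-28.977\,\alpha<1$, we conclude that $2F-1\ge 2.7\cdot 10^{-8}$. Hence $F\ge 1/2+10^{-8}$.
\end{proof}

\section{Extension to $2$-Exchange Systems}
\label{sec:exchange}

Let $\F\subseteq 2^E$ be a nonempty family that is closed under taking subsets and is given by a membership oracle. Following~\cite{FNSW11}, we call $(E,\F)$ a \emph{$2$-exchange system} if, for all $S,B\in\F$, there are sets $X_b\subseteq S\setminus B$, indexed by $b\in B\setminus S$, such that
\begin{itemize}
\item each $X_b$ has at most two elements, and each element lies in at most two of these sets; and
\item $(S\setminus\bigcup_{b\in Y}X_b)\cup Y\in\F$ for every $Y\subseteq B\setminus S$.
\end{itemize}
For matchings, $X_b$ is the set of edges of $S$ that share a vertex with $b$. The next lemma shows that any two feasible sets lie in a matroid intersection contained in $\F$.

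\begin{lemma}
\label{lem:local}
Let $(E,\F)$ be a $2$-exchange system, and let $S,B\in\F$. There are two matroids on $S\cup B$ such that $S$ and $B$ are common independent sets and every common independent set belongs to $\F$.
\end{lemma}

\begin{proof}
Form a graph on $S\cup B$ by joining each $b\in B\setminus S$ to the elements of $X_b$. This graph is bipartite and has maximum degree at most two, so its edges split into two matchings. In the $i$-th matroid, call a set independent if it contains at most one end of each edge of the $i$-th matching. This is a partition matroid.

The common independent sets are exactly the sets that contain no two adjacent vertices, and these include $S$ and $B$. Let $T$ be any such set, and let $Y=T\setminus S$. Then $T$ is a subset of $(S\setminus\bigcup_{b\in Y}X_b)\cup Y$, and hence $T\in\F$.
\end{proof}

\exchangethm*

\begin{proof}
Make the reductions of Section~\ref{sec:notation}, where a set of copies is now feasible if it contains at most one copy of each element and its underlying set lies in $\F$. Then run Algorithm~\ref{alg:main} with this notion of feasibility.

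The analysis in Section~\ref{sec:algorithm} uses only two properties of the constraint. One is that subsets of feasible sets are feasible. The other is Proposition~\ref{prop:graph}, for the final set $S$ and an optimal solution $B$ disjoint from it.

To verify the proposition, apply Lemma~\ref{lem:local} to the underlying sets of $S$ and $B$, and extend the two matroids to the copies as in Section~\ref{sec:notation}. Every short exchange for these matroids is a short exchange for the given system. Hence every pair that is stable for the given system is stable for the two matroids, and their conflict graph has the required property.
\end{proof}

\section{Concluding Remarks}
\label{sec:conclusion}

We have shown that the optimal polynomial-time ratio for submodular matroid intersection is strictly larger than $1/2$. Its exact value remains unknown, and our bound is far from the ratio $1-1/e$ that is achievable for one matroid. Using more than two levels, or several sampling densities, may give a larger constant.

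Our algorithm enumerates very large exchanges, and the auction appears only in its analysis. For linear objectives, the auctions of Huang and Kobayashi~\cite{HK26} need only a nearly linear number of queries. It would be interesting to know whether a ratio close to or above $1/2$ can be reached with comparable efficiency when the objective is submodular.

\end{document}
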